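\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Surj}{Surj}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Log}{Log}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
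\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\OO}{\mathscr O}

\title{The joint Cohen--Lenstra moments of shifted quadratic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $h_1,\dots,h_k$ be distinct polynomials over $\F_q$. We show that the class groups of the fields $\F_q(t)(\sqrt{f+h_i})$ have the joint moments of independent Cohen--Lenstra random groups as $\deg f\to\infty$, for $q$ fixed and large in terms of the moment. The shifts are arbitrary, the error term saves a power uniformly in them, and the estimate persists when the $f+h_i$ are required to be irreducible. The case $k=1$ is the theorem of Landesman and Levy. The main step is a vanishing theorem for the cohomology of fiber products of shifted Hurwitz spaces, which we prove directly in characteristic $p$.
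\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The heuristics of Cohen and Lenstra \cite{CL} model the odd part of the class group of a quadratic field by a random group. It is natural to expect that fields whose discriminants are related only additively, such as $\mathbb Q(\sqrt d)$ and $\mathbb Q(\sqrt{d+1})$, behave like independent samples from this model. This expectation stands to the original heuristics as the prime $k$-tuples conjecture stands to the prime number theorem.

Over $\F_q(t)$, a good deal is now known about one field at a time. Ellenberg, Venkatesh and Westerland \cite{EVW} obtained the moments up to an error which tends to zero with $1/q$. Landesman and Levy \cite{LL24} obtained each moment exactly for all sufficiently large $q$, and then treated other Galois groups and Selmer groups \cite{LL25a,LL25b}. Ma \cite{Ma} recently sharpened the error term. All of these arguments compare a Hurwitz space in characteristic $p$ with one over $\mathbb C$, and then use topology.

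This route is not available for the fields with discriminants $f$ and $f+1$. Their branch points move together, but not freely, so the parameter space is not a configuration space. Moreover, once $\deg f\geq p$, the family can be wildly ramified at infinity. In this paper we compute the joint moments for all tuples of shifts.

\subsection{Results on joint moments}

For a monic squarefree $f\in\F_q[t]$, with $q$ odd, write $\OO_f=\F_q[t][\sqrt f]$. For a finite abelian group $H$ of odd order, put
\[
c_n(H)=\begin{cases}|(\wedge^2H)[q-1]| & \text{if $n$ is odd,}\\ |(\wedge^2H)[q-1]|/|H| & \text{if $n$ is even.}\end{cases}
\]
The main theorem of Landesman and Levy \cite[Theorem 1.2.1]{LL24} states that the average of $|\Surj(\Cl(\OO_f),H)|$ over $f$ of degree $n$ is $c_n(H)+o(1)$, if $q$ is prime to $|H|$ and large in terms of $H$.

\begin{theorem}\label{thm:main}
Let $H_1,\dots,H_k$ be finite abelian groups of odd order. There are constants $C$ and $\delta>0$, depending only on these groups, with the following property. Let $q>C$ be an odd prime power prime to every $|H_i|$, let $n>C$, and let $h_1,\dots,h_k\in\F_q[t]$ be distinct polynomials of degree less than $n$. Let $\cF$ be the set of monic $f\in\F_q[t]$ of degree $n$ such that every $f+h_i$ is squarefree. Then
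\[
\left|\frac1{|\cF|}\sum_{f\in\cF}\prod_{i=1}^k|\Surj(\Cl(\OO_{f+h_i}),H_i)|-\prod_{i=1}^kc_n(H_i)\right|\leq q^{-\delta n}.
\]
\end{theorem}

To our knowledge, no moment involving two nontrivial groups was previously known for fixed $q$ and fixed shifts. Note that $q$ may be a prime, or a high power of a small prime.

Iizuka \cite{Iiz} conjectured that there are arbitrarily long runs $\mathbb Q(\sqrt d),\dots,\mathbb Q(\sqrt{d+k-1})$ of quadratic fields whose class numbers are all divisible by a given prime. For pairs, this is known by explicit constructions, see \cite{KP}. Over $\F_q(t)$ we find such runs with positive density.

\begin{corollary}\label{cor:iizuka}
With notation as in Theorem \ref{thm:main}, and after enlarging $C$, a proportion at least $1/C$ of $f\in\cF$ have the property that $H_i$ is a quotient of $\Cl(\OO_{f+h_i})$ for every $i$.
\end{corollary}

\begin{remark}
As in \cite{LL24}, the lower bound on $q$ depends on the groups, so we do not obtain the limiting distribution for any single $q$. We also do not treat discriminants which are nonlinear polynomials in $f$. Our $\delta$ is small, and for $k=1$ the exponent in \cite{Ma} is much better.
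\end{remark}

\subsection{Results for prime discriminants}

\begin{theorem}\label{thm:primes}
The constants in Theorem \ref{thm:main} can be chosen so that the following also holds. Fix a subset of $\{1,\dots,k\}$, and let $\cF'$ be the set of $f\in\cF$ such that $f+h_i$ is irreducible for every $i$ in this subset. Then
\[
\left|\sum_{f\in\cF'}\prod_{i=1}^k|\Surj(\Cl(\OO_{f+h_i}),H_i)|-|\cF'|\prod_{i=1}^kc_n(H_i)\right|\leq q^{(1-\delta)n}.
\]
\end{theorem}

For example, let $p$ be the characteristic and suppose also that $q>685090p^2$. Sawin and Shusterman \cite{SS} showed that for fixed $h\neq0$ there are $\gg q^n/n^2$ twin primes $f,f+h$ of degree $n$. So the moments of Theorem \ref{thm:main} also hold over twin primes. For the von Mangoldt function on a single Hurwitz space, see the work of Ellenberg and Shusterman \cite{ES}.

\subsection{Cohomology of shifted Hurwitz spaces}

Let $\kappa=\overline\F_p$ with $p$ odd. Identify $\A^n$ with the space of monic polynomials of degree $n$ over $\kappa$, and $\Conf_n$ with its squarefree locus. A \emph{progression} of modulus $M$ is a subvariety $\{f\equiv b\bmod M\}$ of $\A^n$. For $H$ abelian of order prime to $2p$, the braid group $\Br_n$ acts on $H^n$ by
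\begin{equation}\label{eq:action}
\sigma_i(\dots,a_i,a_{i+1},\dots)=(\dots,a_{i+1},2a_{i+1}-a_i,\dots).
\end{equation}
The corresponding cover of $\Conf_n$ is the pointed Hurwitz space for the involutions in $H\rtimes\Z/2\Z$. Let $W_n^H=\Ql[H^n]$ be the associated local system.

\begin{theorem}\label{thm:vanishing}
Let $H_1,\dots,H_k$ be abelian groups of order prime to $2p$. There is $\delta>0$, depending only on these groups, such that the following holds for $n\geq1/\delta$. Let $h_1,\dots,h_k\in\kappa[t]$ be distinct and of degree less than $n$. Let $\cP$ be a progression whose modulus has degree at most $\delta n$, and let $U\subset\cP$ be the locus where every $f+h_i$ is squarefree. Let $\pi_i$ be a direct summand of $W_n^{H_i}$, and suppose some $\pi_i$ has no nonzero $\Br_n$-invariants. Then
\[
H^j\Big(U,\bigotimes_{i=1}^k\pi_i(f+h_i)\Big)=0\qquad\text{for }j<\delta n.
\]
\end{theorem}

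Here $\pi_i(f+h_i)$ denotes the pullback along $f\mapsto f+h_i$. Thus every component of the fiber product of the $k$ Hurwitz spaces over $U$ has the cohomology of $U$ in a linear range.

\subsection{Idea of the proof}

We induct on $k$. Take $h_1=0$, and regard $\cK=\bigotimes_{i\geq2}\pi_i(f+h_i)$ as a weight which is known to have no cohomology in low degrees on any progression. We break $\pi_1$ into pieces of two kinds. Those of the first kind are constant on progressions, so their products with $\cK$ are handled by induction. Those of the second kind have no cohomology in low degrees, whatever $\cK$ is.

To produce the pieces, we mark many roots of $f$ and let the marked points move away from the roots, carrying a dihedral local system of rank two. Up to terms of high degree, each marked point then does one of three things. It may move freely on the line, which raises the cohomological degree. It may carry an extension by zero along the roots of $f$, and we show that this raises the degree too. Or it may sit at a double root of $f$, labeled by an element of $H_1\times H_1^\vee$. Doing this twice produces two large sets of double roots which have nontrivial monodromy around each other, and this again forces vanishing.

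The last two vanishing statements are proved at infinity, where $f$ and $f+h_i$ have the same roots. A Lefschetz theorem reduces them to statements about stalks, and each stalk is computed from a tensor product of nearby cycles, one for each cluster of roots. We only ever need the lowest cohomology group of a factor, so wild ramification does no harm.

Several ingredients have a history. Controlling cohomology by the dimension of a bad locus and by vanishing cycles goes back to Hooley and Katz \cite{Hoo}, and was applied to polynomials by Sawin \cite{Saw}. The operators in Section \ref{sec:algebra} are those behind the metaplectic braid representations of Goldschmidt and Jones \cite{GJ}. The labels are analogues of the electric and magnetic charges of 't Hooft \cite{tH}. The induction starts from the stable homology computed by Landesman and Levy.

\subsection{Outline}

Section \ref{sec:notation} introduces the spaces we use and states the result we need from \cite{LL24,LL25b}. Section \ref{sec:algebra} contains the braid group calculations. In Section \ref{sec:infinity} we prove the two vanishing statements at infinity. We prove Theorem \ref{thm:vanishing} in Section \ref{sec:cohomology}, and the arithmetic results in Section \ref{sec:moments}.

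\section{Notation for strata and local systems}\label{sec:notation}

\subsection{Admissible local systems}\label{subsec:admissible}

Until Section \ref{sec:moments}, varieties are over $\kappa$. Sheaves have $\Ql$ coefficients, with $\ell\neq p$, and we omit Tate twists. We use standard facts about perverse sheaves from \cite{BBD}, in particular Artin's theorem that $Rf_!$ is left t-exact for an affine morphism $f$.

Consider a configuration space of colored points in $\A^1-\Sigma$, for $\Sigma$ a finite set. Once the points are ordered, it lifts to the Witt vectors of $\kappa$ with a normal crossings compactification. We call a local system \emph{admissible} if it has finite monodromy and is tame on the ordered space. Those coming from Hurwitz covers are admissible by Abhyankar's lemma. As usual (compare \cite[Proposition 7.7]{EVW}), we describe admissible local systems by representations of braid groups. We compute over $\mathbb C$ their cohomology, and their extensions to the loci where points collide. This comparison is only applied to the roots of one polynomial at a time.

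Near a degenerate configuration in $\PP^1$, the local fundamental group over $\mathbb C$ is a product, indexed by $x\in\PP^1$, of braid groups of the points near $x$. So an admissible local system is, \'etale locally, a direct sum of tensor products $\bigotimes_x\cL_x$, where $\cL_x$ depends only on the points near $x$. We call the $\cL_x$ \emph{local factors}.

\subsection{The stable homology of Hurwitz spaces}

The following is \cite[Theorem 1.4.7]{LL24} when $\Sigma$ is empty. In general it is the computation of the stable homology of Hurwitz modules in \cite[\S1.4]{LL25b}, applied to a disc with punctures of trivial monodromy. The constants there depend only on the rack.

\begin{theorem}[Landesman--Levy]\label{thm:LL}
Let $H$ be an abelian group of odd order. There are constants $I_0,J_0$, depending only on $H$, with the following property. Let $\Sigma\subset\mathbb C$ be finite, and let $Z$ be a component of the cover of $\Conf_n(\mathbb C-\Sigma)$ defined by \eqref{eq:action}. Then $H_i(Z;\mathbb Q)\to H_i(\Conf_n(\mathbb C-\Sigma);\mathbb Q)$ is an isomorphism for $n>I_0i+J_0$.
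\end{theorem}

\begin{corollary}\label{cor:LL}
Let $\pi$ be a summand of $W^H_n$ without invariants. Let $\Sigma_0\subset\Sigma\subset\A^1$ be finite sets, and let $X(\Sigma,\Sigma_0)\subset\Conf_n$ be the locus of $f$ whose set of roots in $\Sigma$ is $\Sigma_0$. Then $H^i(X(\Sigma,\Sigma_0),\pi)=0$ for $n>I_0(i+2|\Sigma_0|)+J_0$.
\end{corollary}

\begin{proof}
For $\Sigma_0=\emptyset$ this restates Theorem \ref{thm:LL}. For $x\in\Sigma_0$, the variety $X(\Sigma,\Sigma_0)$ is a smooth divisor in $X(\Sigma-x,\Sigma_0-x)$ with complement $X(\Sigma,\Sigma_0-x)$. Now use the Gysin sequence and induct on $|\Sigma_0|$.
\end{proof}

\subsection{Strata}

\begin{notation}\label{not:data}
We fix the following data:
\begin{enumerate}
\item distinct polynomials $h_1=0,h_2,\dots,h_k$ of degree less than $n$, and admissible local systems $\pi_2,\dots,\pi_k$ on $\Conf_n$;
\item a finite set $\Sigma\subset\A^1$ containing the roots of $h_2,\dots,h_k$;
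\item monic polynomials $f_\Sigma$ and $M$ with all roots in $\Sigma$, where $f_\Sigma$ is squarefree, and a class $b\in(\kappa[t]/M)^\times$.
\end{enumerate}
Let $V\subset\A^n$ be the locus of $f=f_\Sigma f'$ such that $f'$ has no root in $\Sigma$, $f'\equiv b\bmod M$, the polynomials $f+h_2,\dots,f+h_k$ are squarefree, and $f$ has at least $3n/4$ distinct roots. Let $\cK$ be the local system $\bigotimes_{i\geq2}\pi_i(f+h_i)$ on $V$.
\end{notation}

\begin{definition}
Let $A$ be a finite set, with a multiplicity $m_a\geq0$ for each $a\in A$. Let $\overline S$ be the variety of tuples $(g,(z_a)_{a\in A})$, where the \emph{marked points} $z_a\in\A^1-\Sigma$ are distinct, $g$ is monic with no root in $\Sigma$, and
\[
f=f_\Sigma\cdot g\cdot\prod_{a\in A}(t-z_a)^{m_a}
\]
has degree $n$. The associated \emph{stratum} is the open subset $j:S\to\overline S$ where $g$ is squarefree and all $g(z_a)\neq0$. Its \emph{size} is
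\[
\deg M+\deg f_\Sigma+\sum_{a\in A}(m_a+1).
\]
Write $S_V$ and $\overline S_V$ for the loci where $f\in V$. For a local system $\cL$ on $S$ and a complex $E$ on $\overline S$, put
\[
\HH^i(\cL)=H^i(S_V,\cL\otimes\cK),\qquad \HH^i(E)=H^i(\overline S_V,E\otimes\cK).
\]
We say $\cL$ or $E$ is \emph{$B$-acyclic} if these groups vanish for $i<B$.
\end{definition}

\begin{remark}\label{rem:transverse}
Suppose the size is at most $n/4$. At any point of $\overline S_V$, the polynomial $f$ has at least $n/2$ simple roots, so $g$ has at least $\deg M$ unmarked simple roots. Moving these changes $f'\bmod M$ submersively. Hence $\overline S_V$ is smooth and transverse to all loci defined by collisions. In particular, the extensions of admissible local systems used below commute with restriction to $\overline S_V$, and $\HH^i(Rj_*\cL)=\HH^i(\cL)$.
\end{remark}

\section{Algebra of the braid action}\label{sec:algebra}

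In this section we fix $H$ and write $W_N=W_N^H$.

\subsection{Labels}

Let $D=H\times H^\vee$, where $H^\vee=\mathrm{Hom}(H,\Ql^\times)$. Define a quadratic form and a perfect pairing on $D$ by
\[
Q(m,e)=e(m),\qquad\langle(m,e),(m',e')\rangle=e(m')e'(m).
\]
An element or subgroup of $D$ is \emph{isotropic} if $Q$ is trivial on it.

Formula \eqref{eq:action} also defines an action on $\Z^N$. The half twist $\sigma_\alpha$ along an arc $\alpha$ joining two strands acts as $a\mapsto a+d(a)v$, with $v$ and $d$ primitive and determined up to a common sign. For $\sigma_i$ we take $d(a)=a_{i+1}-a_i$ and let $v$ be the sum of the $i$th and $(i+1)$st basis vectors. The group $D$ acts on $W_N$ by
\[
Y_\alpha(m,e)[a]=e(d(a))\,[a+mv].
\]
A vector has \emph{label} $\mu\in D$ along $\alpha$ if each $Y_\alpha(\lambda)$ multiplies it by $\langle\lambda,\mu\rangle$. Labels are well defined up to sign. If $\mu=(m',e')$, such a vector is supported where $d(a)=m'$, and translation by $mv$ multiplies it by $e'(m)$. Therefore
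\begin{equation}\label{eq:twist}
\sigma_\alpha\text{ acts by }Q(\mu)\text{ on vectors of label }\mu\text{ along }\alpha.
\end{equation}
In particular $\sigma_\alpha$ has odd order on $W_N$.

We also use the actions $Z_1,\dots,Z_N$ of $D$ given by
\[
Z_i(m,e)[a]=e(a_i)\,[a+(m,\dots,m,0,-m,\dots,-m)],
\]
with $0$ in the $i$th place. Evaluating on $[a]$ shows that
\begin{equation}\label{eq:commute}
Z_i(\lambda)Z_j(\mu)=\langle\lambda,\mu\rangle Z_j(\mu)Z_i(\lambda)\qquad(i<j).
\end{equation}
For isotropic $\lambda$, the operators $Z_i=Z_i(\lambda)$ therefore commute. In the same way one checks that $Z_{i+1}Z_i^{-1}$ is the operator $Y(\lambda)$ of $\sigma_i$, and that
\begin{equation}\label{eq:conjugate}
\sigma_i^{-1}Z_i\sigma_i=Z_{i+1},\qquad\sigma_i^{-1}Z_{i+1}\sigma_i=Z_{i+1}^2Z_i^{-1},\qquad\sigma_i^{-1}Z_j\sigma_i=Z_j\quad(j\neq i,i+1).
\end{equation}
So every $Y_\alpha(\lambda)$ is a monomial in the $Z_i(\lambda)$.

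\subsection{Pairs of strands with an isotropic label}

Fix an isotropic $\lambda\neq0$, and decompose $W_N=\bigoplus_\zeta W_\zeta$ according to the eigenvalues $\zeta=(\zeta_1,\dots,\zeta_N)$ of the $Z_i(\lambda)$. For a root of unity $\xi$ of odd order, let $\rho(\xi)$ be the reflection of $\Ql^2$ given by $e_\pm\mapsto\xi^{\pm2}e_\mp$. Let $\cE_\zeta$ be the rank two local system on the complement of $N$ points in the plane whose monodromy on the standard generators is $\rho(\zeta_1),\dots,\rho(\zeta_N)$.

\begin{lemma}\label{lem:line}
Consider the subspace of $W_{N+2}$ with label $\pm\lambda$ along the last two strands. View it as a local system on the space of configurations of $N$ points and one more point $z$, which carries these two strands.
\begin{enumerate}
\item This local system is $\bigoplus_\zeta W_\zeta\otimes\cE_\zeta(z)$. The identification respects the operators $Z_i(\lambda)$ for $i\leq N$, and the labels along $\sigma_1,\dots,\sigma_{N-1}$.
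\item Along the divisor where $z$ meets one of the $N$ points, the inertia invariants form the pullback of $W_N$.
\item If two of the $N$ strands have label $\pm\mu$ along an arc, the loop of $z$ around that arc has eigenvalues $\langle\lambda,\mu\rangle^{\pm2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega=\sum_{\tau\in H}[\tau,\tau]$. The subspace of label $0$ is $W_N\otimes\Omega$. By \eqref{eq:commute}, the map
\[
w\otimes e_\pm\longmapsto Z_{N+1}^{\pm1}(w\otimes\Omega)
\]
identifies $W_N\otimes\Ql^2$ with the subspace of label $\pm\lambda$, and respects the stated operators and labels. It is $\Br_N$-equivariant by \eqref{eq:conjugate}.

The loop of $z$ around the $N$th strand is $x=\sigma_N\sigma_{N+1}^2\sigma_N$. On the last three entries it acts by
\[
(a,b,c)\mapsto(a-2b+2c,\ 2a-5b+4c,\ 2a-4b+3c).
\]
So $x$ fixes $w\otimes\Omega$, and $x^{-1}Z_{N+1}x=Z_N^2Z_{N+1}^{-1}(Z_{N+2}Z_{N+1}^{-1})^4$. The last factor also fixes $w\otimes\Omega$. Hence $x$ acts on $W_\zeta\otimes\Ql^2$ by $\rho(\zeta_N)$. Conjugating by $\Br_N$ gives the other standard loops and proves (1).

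The group generated by the $\rho(\xi)$ permutes the vectors $\xi^{-1}e_++\xi e_-$, and each reflection fixes exactly one of them. So the inertia invariants of $\cE_\zeta$ at a puncture have a canonical generator, which gives (2). For (3), the loop around strands $i,i+1$ acts by the product of $\rho(\zeta_i)$ and $\rho(\zeta_{i+1})$, and $\zeta_{i+1}/\zeta_i=\langle\lambda,\mu\rangle^{\pm1}$.
\end{proof}

Since $\langle\lambda,\lambda\rangle=1$, iterating the lemma shows that $r$ pairs of label $\pm\lambda$ give the local system $\bigoplus_\zeta W_\zeta\otimes\cE_\zeta(z_1)\otimes\cdots\otimes\cE_\zeta(z_r)$.

\subsection{Standard local systems}

Let $S$ be a stratum with $\deg g\geq3$. Attach one strand to each root of $f_\Sigma g$, and some number of parallel strands to each marked point. This number need not be $m_a$. Using the constant framing of the plane, we obtain a homomorphism $\pi_1(S)\to\Br_N$, so $W_N$ becomes an admissible local system on $S$.

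\begin{definition}
A local system on $S$ is \emph{standard} if it is a direct sum of subsystems of such $W_N$. For an isotropic subgroup $I\subset D$, it has \emph{level $I$} if all its labels along an arc joining two roots of $g$ lie in $I^\perp$. The choice of arc does not matter, since $\pi_1(S)$ permutes these arcs transitively.

Suppose a marked point $z_a$ carries two strands, along which the local system has label $\pm\mu$ for an isotropic $\mu\neq0$. We call $z_a$ a \emph{$\mu$-line} if $m_a=0$, and a \emph{$\mu$-node} if $m_a=2$.

A local system on $S$ is \emph{elementary} if it is constant on each locus where all the $z_a$ and all the values $g(z_a)$ are fixed.
\end{definition}

\begin{lemma}\label{lem:elementary}
If $I^\perp-I$ contains no isotropic element, every local system of level $I$ is elementary.
\end{lemma}

\begin{proof}
The subgroup $I+(I^\perp\cap(H\times1))$ is isotropic of order $|H|$. It must equal $I$, so $I=I^\perp$. By \eqref{eq:twist}, half twists of two roots of $g$ act trivially.

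Let $\sigma$ be the half twist of a root of $g$ with a root of $f_\Sigma$. Then $\sigma^2$ comes from $\pi_1(S)$, and $\sigma$ acts on $W_N$ as a power of $\sigma^2$. So $\sigma$ preserves our subsystem, and the braid relation with a half twist of two roots of $g$ shows that it acts trivially. The other points of $\Sigma$ carry no strands.

Now fix the $z_a$. The quotient of the braid group of a planar surface by its half twists is the first homology of the surface. Hence the monodromy factors through the winding numbers of the functions $g(z_a)$.
\end{proof}

\section{Vanishing at infinity}\label{sec:infinity}

\subsection{Two vanishing statements}

The goal of this section is the following proposition. It holds for all data as in Notation \ref{not:data}.

\begin{proposition}\label{prop:infinity}
There is $\eta>0$, depending only on $k$, such that the following hold for every stratum $S$ of size at most $\eta n$ and every $r\geq1$.
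\begin{enumerate}
\item[(a)] Let $A_0\subset A$ consist of $r$ marked points of multiplicity $0$, and let $j_0$ be the inclusion in $\overline S$ of the locus where $g(z_a)\neq0$ for all $a\in A_0$. For any admissible $\cL$ on $S$, the complex $j_{0!}j_0^*Rj_*\cL$ is $2r$-acyclic.
\item[(b)] Assume $r\geq\deg M$. Let $A_1,A_2\subset A$ be disjoint, with $m_a$ constant on each, $|A_1|=4r$ and $|A_2|\in\{0,4r\}$. Let $\cL$ be an admissible local system on the quotient of $S$ by the permutations of $A_1$ and of $A_2$. Suppose either that the half twists of two points of $A_1$ act on $\cL$ without invariants, or that $A_2\neq\emptyset$ and the full twists of a point of $A_1$ with a point of $A_2$ act without invariants. Then $\cL$ is $r$-acyclic.
\end{enumerate}
\end{proposition}

In (b), cohomology is taken on the quotient. We prove the two parts together. Let $s$ be the size of $S$ and let $d=\deg g$. Note that $1\leq r\leq s\leq\eta n$, so $n$ is large if $\eta$ is small.

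\subsection{Reduction to stalks}

Let $T$ be the configuration space in $\A^1-\Sigma$ of all the marked points in case (a), and of those outside $A_1\cup A_2$ in case (b). Let $P$ be the product of $T$, the space $\PP^d$ of binary forms $g$, and, in case (b), a space $\PP^{4r}$ of divisors on $\PP^1$ for each nonempty $A_i$. Over $P$ we regard $f$ as a binary form of degree $n$, and we let $\varepsilon$ be its coefficient of $t^n$. The monic polynomial is $f/\varepsilon$, so its shifts are proportional to the forms
\[
f+\varepsilon h_i.
\]
Let $K$ be the derived direct image on $P$ of the complex whose cohomology we want to bound, including the factor $\cK$. By Remark \ref{rem:transverse},
\begin{equation}\label{eq:perverse}
K\in{}^pD^{\geq\dim P-\deg M}.
\end{equation}

Define $\Lambda\subset P$ by $g(\infty)=0$ together with the following conditions. In case (a), require $g(z_a)=0$ for $a\in A_0$. In case (b), choose distinct $x_1,\dots,x_r\in\A^1-\Sigma$, and require each divisor of degree $4r$ to contain $2x_1+\dots+2x_r$. Note that $\varepsilon=0$ on $\Lambda$.

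For $y\in\Lambda$, let $\Sigma_y\subset\PP^1$ consist of $\infty$, the roots of $Mf_\Sigma$, the marked points, the multiple roots of $g$, and the roots of $g$ in $\Sigma$. Let $e(y)$ be the number of roots of $g$ in $\Sigma_y$, counted with multiplicity. Call $y$ \emph{good} if $e(y)\leq n/(10k+20)$.

\begin{lemma}\label{lem:lefschetz}
Let $B=2r$ in case (a) and $B=r$ in case (b). If $\eta$ is small and $K_y\in D^{\geq B}$ for every good $y$, then $H^i(P,K)=0$ for $i<B$.
\end{lemma}

\begin{proof}
We pass from $P$ to $\Lambda$ in steps, each of which replaces a factor $\PP^N$ by a linear subbundle of some codimension $c$. Its complement is covered by $c$ open sets which are affine over the remaining factors. By \eqref{eq:perverse} and Artin's theorem, restriction is injective on $H^i$ for $i\leq N-c-\deg M$. The subbundle is locally cut out by $c$ equations, so the analogue of \eqref{eq:perverse} holds on it. In every step $N-c-\deg M\geq B$. Hence $H^i(P,K)\to H^i(\Lambda,K)$ is injective for $i<B$.

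A root of $g$ at a prescribed point imposes one condition, and a root of multiplicity $m\geq2$ elsewhere imposes $m-1\geq m/2$. So the points which are not good lie in a closed subset of $\Lambda$ of codimension at least $n/(20k+40)-r-1$. This exceeds $B+\deg M$ if $\eta$ is small. The cohomology of $K|_\Lambda$ with supports in this subset then vanishes below degree $B$, by the perverse bound. On the complement, the cohomology vanishes below degree $B$ by hypothesis.
\end{proof}

\subsection{A product decomposition}

Fix a good point $y$, and work on the strict henselization of $P$ at $y$. Normalize $g$ by $g(x_0)=1$ for a suitable $x_0\notin\Sigma_y$, and normalize the other forms likewise. For $x\in\Sigma_y$, write forms as polynomials in $\tau=t-x$, or in $\tau=1/t$ if $x=\infty$. The \emph{local part} of a polynomial is its monic factor whose roots specialize to $\tau=0$.

Write $f=\varphi_xu_x$, where $\varphi_x$ is the local part of $f_\Sigma\prod_a(t-z_a)^{m_a}$. Let $G_x$ be the local part of $\tau^2Mf_\Sigma\prod_{i=1}^k(f+\varepsilon h_i)^2$, let $N_x=\deg G_x$, and let $\gamma_x$ be the remainder of $u_x$ on division by $G_x$. Let $X_x$ be the affine space whose coordinates record the marked points near $x$ and a polynomial $\gamma_x$ of degree less than $N_x$. Then $\varepsilon=\varphi_\infty(0)\gamma_\infty(0)$ is a function on $X_\infty$.

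\begin{lemma}\label{lem:smooth}
If $\eta$ is small, the resulting map to $\prod_{x\in\Sigma_y}X_x$ is smooth at $y$.
\end{lemma}

\begin{proof}
Hold the marked points fixed, and denote a first order variation by a dot. We have $\sum_xN_x\leq(2k+3)(s+e(y)+1)\leq d$. So the jets $\dot u_x\bmod\tau^{N_x}$ can be prescribed arbitrarily by varying $g$.

Let $m=\ord_xf$ at $y$. At $y$ we have $G_x=\tau^{N_x}$, and $\dot\gamma_x$ is congruent modulo $\tau^{N_x}$ to $\dot u_x$ minus a fixed multiple of $\dot G_x$. Now $\dot G_x$ is divisible by $\tau^{N_x-m}$. It depends only on $\dot u_x\bmod\tau^m$ and on $\dot\varepsilon$, and the latter depends only on $\dot u_\infty\bmod\tau$. Since $N_x-m>m$, the map $(\dot u_x)_x\mapsto(\dot\gamma_x)_x$ on jets is unipotent, hence surjective.
\end{proof}

Since $\gamma_x\equiv u_x\bmod G_x$, the polynomials $\gamma_x$ and $\varphi_x\gamma_x+\varepsilon h_i$ have the same local parts as $g$ and $f+\varepsilon h_i$. The congruence $f\equiv\varepsilon bf_\Sigma\bmod Mf_\Sigma$ can also be tested at $x$ on $\varphi_x\gamma_x$. So all the conditions and all the local factors at $x$ are pulled back from $X_x\times\A^1_\varepsilon$, or from $X_\infty$ if $x=\infty$. Outside $\Sigma_y$ the local factors are trivial. The condition that $f$ have $3n/4$ distinct roots holds throughout a neighborhood of $y$.

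We now apply smooth base change, the K\"unneth formula for direct images over the generic point of $\A^1_\varepsilon$, and the K\"unneth formula for nearby cycles \cite[Th\'eor\`eme 4.7]{Ill}. The last of these says that nearby cycles commute with external products over a trait, with no tameness hypothesis. We find that $K_y$ is a finite direct sum of complexes
\begin{equation}\label{eq:kunneth}
R\Gamma\Big(\mathcal I,\bigotimes_{x\in\Sigma_y}\Psi_x\Big).
\end{equation}
Here $\mathcal I$ is the inertia group at $\varepsilon=0$, and $\Psi_x\in D^{\geq0}$ is the stalk of the nearby cycles of the direct image of the local factor at $x$.

\subsection{The local factors}

By Lemma \ref{lem:lefschetz} and \eqref{eq:kunneth}, the next two lemmas complete the proof of Proposition \ref{prop:infinity}. In both, $x\notin\Sigma$ is a finite point, so $h_i(x)\neq0$ for $i\geq2$. We will use the following observation.
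\begin{itemize}
\item[$(\dagger)$] Let $\varphi$ have its roots near $x$, let $\varepsilon\neq0$, and let $\gamma$ be generic among polynomials of degree less than $N$, where $N\geq2$. Then $\varphi\gamma+\varepsilon h_i$ is squarefree for $i\geq2$.
\end{itemize}
Indeed, it does not vanish at the roots of $\varphi$, and a double root at any other given point imposes two independent conditions on $\gamma$.

\begin{lemma}
In case (b), $\Psi_x\in D^{\geq1}$ for $x\in\{x_1,\dots,x_r\}$.
\end{lemma}

\begin{proof}
The group $H^0(\Psi_x)$ consists of sections of the local factor of $\cL\otimes\cK$ on a dense open subset of the Milnor fiber. This fiber is irreducible, since $X_x\times\A^1$ is smooth over $\A^1$. Consider the divisor on which two marked points collide as in the hypothesis of (b). It passes through $y$ and is flat over $\A^1_\varepsilon$, so it meets the Milnor fiber. At its generic points $\cK$ is unramified by $(\dagger)$, while $\cL$ has no inertia invariants. So there are no nonzero sections.
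\end{proof}

\begin{lemma}
In case (a), $\Psi_x\in D^{\geq2}$ when $x$ is the position of $z_a$ with $a\in A_0$.
\end{lemma}

\begin{proof}
Here $\varphi_x=1$, and $X_x$ has coordinates $(\gamma,z)$, where $z$ is the marked point. Let $m\geq1$ be the order of $g$ at $x$. The local factor of $\cL$ is a representation of the braid group of $m$ roots and the point $z$. It therefore extends to an admissible local system on the space of all such configurations in $\A^1$. Take its derived direct image on the locus in $\A^m\times\PP^1$ where $z$ is not a root, and extend by zero. Call the result $E$. The complex $\Psi_x$ is formed from $E\otimes\cK_x$, where the local factor $\cK_x$ of $\cK$ depends on $(\gamma,\varepsilon)$ but not on $z$.

Let $R$ be the derived direct image of $E$ on $\A^m$. The complex $E[m+1]$ is perverse, and the complement of the roots in $\PP^1$ is affine over $\A^m$. So $R\in{}^pD^{\geq m+1}$ by Artin's theorem. Hence $R\in D^{\geq1}$, and $\mathcal H^1(R)$ has no nonzero sections supported in positive codimension.

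When all $m$ roots are close to a point $x'$ and $z$ is not, $E$ is a sum of external products of complexes on $\A^m$ with Kummer sheaves in $z-x'$. A Kummer sheaf on $\mathbb G_m$, extended by zero at $0$ and by derived direct image at $\infty$, has no cohomology. This has two consequences. First, $R$ has zero stalk at $\tau^m$. Second, the nearby cycles formed from $E\otimes\cK_x$ along the $z$-line $\PP^1$ have total cohomology equal to their stalk $\Psi_x$ at $z=x$. By proper base change,
\[
\Psi_x=R\Gamma(\mathcal M,R\otimes\cK_x).
\]
Here $\mathcal M$ is the open subset of the Milnor fiber of the $(\gamma,\varepsilon)$-space on which $\cK_x$ is defined. It maps to $\A^m$ by taking the local part of $\gamma$, and this map is a limit of smooth maps.

It follows that $H^0(\Psi_x)=0$ and $H^1(\Psi_x)=H^0(\mathcal M,\mathcal H^1(R)\otimes\cK_x)$. By $(\dagger)$ with $\varphi=\tau^m$, some point of $\mathcal M$ maps to $\tau^m$. Any section vanishes near that point. Since $\mathcal M$ is irreducible, the section is supported in positive codimension, and so it is zero.
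\end{proof}

\section{Computing the cohomology}\label{sec:cohomology}

In \S\ref{subsec:lines}--\S\ref{subsec:devissage} we reduce the acyclicity of standard local systems to that of elementary ones. In \S\ref{subsec:sieve} we reduce the latter to a statement about progressions, and in \S\ref{subsec:proof} we prove Theorem \ref{thm:vanishing}. We may assume $\eta\leq1/6$.

\subsection{Local systems with many lines}\label{subsec:lines}

\begin{lemma}\label{lem:manylines}
Let $\cL$ have level $I$, and suppose that $r$ marked points are $\lambda$-lines, where $\lambda\in I^\perp$. Then $\cL$ is the direct sum of an $r/2$-acyclic local system and one of level $I+\Z\lambda$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:line}, we may assume $\cL\subset\bigoplus_\zeta W_\zeta\otimes\cE_\zeta^{\boxtimes r}$. Restrict $\cE_\zeta$ to the curve $X$ obtained by removing $\Sigma$, the roots of $g$ and the other marked points from $\A^1$. Split the sum in two according to whether $H^0(X,\cE_\zeta)$ vanishes. The two parts are sub-local systems. By \eqref{eq:commute}, the projections onto them preserve level $I$.

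Suppose $H^0(X,\cE_\zeta)\neq0$. Distinct reflections have no common fixed vector, so $\zeta_i=\zeta_{i+1}$ for two adjacent roots of $g$. The labels there lie in $\lambda^\perp$. So the constituents of $\cL$ in this part have level $I+\Z\lambda$.

For the other part, forget the $r$ lines. This does not change $f$. It is a fibration whose fiber is the ordered configuration space of $r$ points in $X$. As in \cite{Tot}, the $i$th direct image of the constant sheaf from this space to $X^r$ is a sum of constant sheaves on diagonals of codimension $i$. At least $r-2i$ coordinates are not involved in such a diagonal, and $H^0(X,\cE_\zeta)=0$. So the fiber has cohomology only in degrees at least $\min_i\max(i,r-i)\geq r/2$. The Leray spectral sequence finishes the proof.
\end{proof}

\subsection{Creating lines and nodes}

\begin{lemma}\label{lem:round}
Let $\cL$ have level $I$ on a stratum of size $s$, and let $\lambda\in I^\perp-I$ be isotropic. Let $B,R\geq1$ be integers, put $r=7B+R$, and assume $s+4r\leq\eta n$. Suppose the following are $2B$-acyclic on all strata of size at most $s+4r$:
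\begin{enumerate}
\item local systems of level $I+\Z\lambda$;
\item local systems of level $I$ which have the nodes of $\cL$, with the same labels, and $R$ further nodes whose labels $\mu$ satisfy $\langle\lambda,\mu\rangle\neq1$.
\end{enumerate}
Then $\cL$ is $B$-acyclic.
\end{lemma}

\begin{proof}
\emph{Step 1: adding lines.} We may assume $\cL$ is the largest subsystem of some $W_N$ with level $I$ and the given labels at the nodes. By \eqref{eq:commute}, it is stable under $Z_i(\lambda)$ for each strand outside the nodes. It is also stable under $Y(\lambda)$ at each node. Let $S^+$ be obtained from $S$ by adding $r$ marked points of multiplicity $0$, indexed by $a=1,\dots,r$. By Lemma \ref{lem:line}, the subspace $\cL^+=\cL\otimes(\Ql^2)^{\otimes r}$ of $W_{N+2r}$ is a local system of level $I$ on $S^+$, and the new points are $\lambda$-lines.

Let $\Delta_a\subset\overline{S}{}^+$ be the divisor $g(z_a)=0$, and let $\Delta'_a\subset\Delta_a$ be the locus where $z_a$ is a multiple root of $g$. For a perverse sheaf $X$ on $\overline S{}^+$, define the following perverse sheaves:
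\begin{itemize}
\item $\mathsf E_aX$ is the extension by zero of the restriction of $X$ to the complement of $\Delta_a$;
\item $\mathsf N_aX$ is the smallest subobject of $\ker(\mathsf E_aX\to X)$ which agrees with it outside $\Delta'_a$;
\item $\mathsf F_aX$ is the derived direct image of the restriction of $\mathsf N_aX$ to $\Delta_a-\Delta'_a$.
\end{itemize}
Define $\mathsf P_a,\mathsf K_a,\mathsf C_a$ by the exact sequences
\[
0\to\mathsf N_a\to\mathsf E_a\to\mathsf P_a\to0,\qquad 0\to\mathsf K_a\to\mathsf N_a\to\mathsf F_a\to\mathsf C_a\to0.
\]
We apply these functors to $X=Rj_*\cL^+[\dim S^+]$. Each changes only the local factor at $z_a$, and the $z_a$ are distinct. So the functors with one index preserve the exact sequences with any other index. It follows that $\mathsf F_1\cdots\mathsf F_rX$ is an iterated extension, in the derived category, of the objects
\begin{equation}\label{eq:pieces}
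\mathsf G_1\cdots\mathsf G_rX,\qquad\mathsf G_a\in\{\mathsf P_a[-1],\ \mathsf E_a,\ \mathsf K_a[1],\ \mathsf C_a\}.
\end{equation}

Let $S_r\to S$ be the finite \'etale cover given by choosing $r$ distinct ordered roots of $g$. By Lemma \ref{lem:line}(2), $\mathsf F_1\cdots\mathsf F_rX$ is a shift of the derived direct image of $\cL|_{S_r}$. From now on we shift all objects so that $\cL|_{S_r}$ sits in degree $0$. By transfer, it suffices to show that each object \eqref{eq:pieces} is $B$-acyclic.

\emph{Step 2: the generic part of $\mathsf K_a$.} Near a generic point of $\Delta'_a$ there are two roots of $g$ close to $z_a$. Let $\sigma$ be their half twist. In $\Delta_a$, the monodromy around $\Delta'_a$ is $\sigma^2$. By minimality, $\mathsf N_a$ is a quotient of the extension by zero of its restriction to $\Delta_a-\Delta'_a$. So $\mathsf K_a$ is generically a quotient of the $\sigma^2$-invariants of this restriction, in which the $a$th pair of strands has been removed. By \eqref{eq:twist}, the labels $\mu$ of these invariants along $\sigma$ are isotropic.

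We claim that only labels with $\langle\lambda,\mu\rangle\neq1$ occur in $\mathsf K_a$. On the summand where $\langle\lambda,\mu\rangle=1$, the two roots have the same reflection. So $\cE_\zeta$ is locally the sum of the trivial character and the quadratic character of $g(z_a)$. The quadratic character has no inertia invariants along $\Delta_a$, and so contributes nothing to $\mathsf N_a$.

For the trivial character, write the local part of $g$ as $(t-c)^2-u$. The local system is then pulled back from the punctured $u$-line. Let $X'$ be the perverse sheaf obtained by pulling back its derived direct image across $u=0$. The divisor $\Delta_a$ is given by $u=(z_a-c)^2$. Since $\sigma$ has odd order, the groups generated by $\sigma$ and $\sigma^2$ have the same cohomology, and so $X'|_{\Delta_a}[-1]=\mathsf F_a$. Thus $\mathsf F_a$ is the kernel of $\mathsf E_a\to X'$, and it contains $\mathsf N_a$ by minimality. Hence $\mathsf K_a=0$ on this summand, which proves the claim.

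\emph{Step 3: filtering by multiplicity.} Filter an object \eqref{eq:pieces} by cohomology with supports in the loci $\ord_{z_a}g\geq m$. We call this \emph{expanding} the index $a$. After expanding all indices and passing to cohomology sheaves, the pieces are derived direct images of shifted local systems $\cL'[-e]$ on strata where $z_a$ has some multiplicity $m_a$.

Over $\mathbb C$, a neighborhood of such a stratum is its product with the spaces of small clusters at the $z_a$. So $\cL'$ is a sum of constituents of $\cL^+$, with $m_a$ further strands attached to $z_a$. In particular $\cL'$ has level $I$ and retains the nodes of $\cL$.

The degree $e$ is a sum of contributions from the indices. The costalk of a perverse sheaf along a stratum of dimension $d'$ lies in degrees at least $-d'$. The locus $\ord_{z_a}g=m$ has codimension $m$. With our normalization, this gives the following table.
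\[
\begin{array}{c|c|c|l}
\mathsf G_a&\text{multiplicity}&\text{contribution to }e&\\\hline
\mathsf P_a[-1]&m_a\geq0&\geq m_a&\text{a $\lambda$-line if }m_a=0\\
\mathsf E_a&m_a\geq0&\geq m_a-1&\\
\mathsf K_a[1]&m_a\geq2&\geq m_a-2&\text{a $\mu$-node with $\langle\lambda,\mu\rangle\neq1$ if }m_a=2\\
\mathsf C_a&m_a\geq2&\geq m_a-1&
\end{array}
\]
For the third row we have used Step 2 and decomposed by labels.

\emph{Step 4: conclusion.} Let $\alpha$ be the number of indices with $\mathsf G_a=\mathsf E_a$. First suppose $\alpha\geq B$, and expand only the other indices. The pieces are complexes as in Proposition \ref{prop:infinity}(a), with $|A_0|=\alpha$, placed in some degree $e\geq-\alpha$. Those with $e\geq B$ are trivially $B$-acyclic. For the rest, the table gives $\sum m_a\leq2r+B\leq3r$, so the stratum has size at most $s+4r$. The proposition then gives vanishing below degree $2\alpha+e\geq B$.

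Now suppose $\alpha<B$, and expand all indices. Again only pieces $\cL'[-e]$ with $e<B$ matter, and they live on strata of size at most $s+4r$. Since $e>-B$, it is enough to show that $\cL'$ is $2B$-acyclic. Every index which is not of type $\mathsf E$, and is not a line or node as in the table, contributes at least $1$ to $e$. So there are fewer than $2B$ such indices. Hence $\cL'$ has at least $4B$ new $\lambda$-lines or at least $R$ new nodes. In the first case apply Lemma \ref{lem:manylines} and hypothesis (1). In the second, apply hypothesis (2).
\end{proof}

\subsection{Reduction to elementary local systems}\label{subsec:devissage}

\begin{proposition}\label{prop:devissage}
Let $B\geq1$ be an integer with $B'=(300|D|)^{|H|}B\leq\eta n$. Suppose all elementary standard local systems on strata of size at most $B'$ are $B'$-acyclic. Then all standard local systems on strata of size at most $B$ are $B$-acyclic.
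\end{proposition}

\begin{proof}
Let $\mathrm{Ac}(I,B)$ be the assertion that local systems of level $I$ on strata of size at most $B$ are $B$-acyclic. We want $\mathrm{Ac}(0,B)$. For maximal isotropic $I$, we have $\mathrm{Ac}(I,B')$ by Lemma \ref{lem:elementary}. Chains of isotropic subgroups have length less than $|H|$. So it suffices to prove $\mathrm{Ac}(I,B)$ for $I$ not maximal and $300|D|B\leq\eta n$, assuming $\mathrm{Ac}(I',300|D|B)$ for all $I'\supsetneq I$.

Choose an isotropic $\lambda\in I^\perp-I$, and apply Lemma \ref{lem:round} with $R=16|D|B$. By the pigeonhole principle, we are reduced to the $2B$-acyclicity of local systems of level $I$ with $16B$ nodes of a common label $\pm\mu$, where $\langle\lambda,\mu\rangle\neq1$. This $\mu$ is isotropic. It lies in $I^\perp$, since the new nodes in the proof of Lemma \ref{lem:round} arise from pairs of roots of $g$. It does not lie in $I$, since $\lambda\in I^\perp$.

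Apply Lemma \ref{lem:round} again, with $(\mu,2B,16B)$ in place of $(\lambda,B,R)$. We are reduced to the $4B$-acyclicity of local systems with a set $A_1$ of $16B$ nodes of label $\pm\mu$, and a set $A_2$ of $16B$ nodes whose labels pair nontrivially with $\mu$. All strata encountered have size at most
\[
B+4(7+16|D|)B+4(14+16)B\leq300|D|B,
\]
so hypothesis (1) of the lemma holds both times.

By Lemma \ref{lem:line}(3), and because $|D|$ is odd, the full twist of a point of $A_1$ with a point of $A_2$ has no invariants. This remains true after pushing forward to the quotient by the permutations of $A_1$ and $A_2$. Since $4B\geq\deg M$, Proposition \ref{prop:infinity}(b) applies with $r=4B$.
\end{proof}

For $k=1$ there is no weight $\cK$ to make elementary local systems acyclic. In that case we use a relative version of $\HH$.

\begin{notation}\label{not:relative}
Suppose $k=1$ and $\Sigma$ is the set of roots of $M$. Let $V_0\supset V$ be defined as in Notation \ref{not:data}, but without the congruence. It maps to the algebraic group $J=(\kappa[t]/M)^\times$ by $f\mapsto f'$. The group $J$ is the product of a torus and an affine space. Let $\Log_\nu$ be the local system on $J$ of polynomial functions of degree less than $\nu$ on the pro-$\ell$ fundamental group of the torus. It is an iterated extension of constant sheaves, and $\varinjlim_\nu H^*(J,\Log_\nu)=\Ql$. Evaluation gives a map from $\Log_\nu$ to the skyscraper sheaf at $b$. Put
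\[
\HH^i_{\mathrm{rel}}(E)=\varinjlim_\nu H^i\Big(\mathrm{fib}\big(R\Gamma(\overline S_{V_0},E\otimes\Log_\nu)\to R\Gamma(\overline S_V,E)\big)\Big),
\]
and $\HH^i_{\mathrm{rel}}(\cL)=\HH^i_{\mathrm{rel}}(Rj_*\cL)$.
\end{notation}

\begin{remark}\label{rem:relative}
Proposition \ref{prop:devissage} also holds for $\HH_{\mathrm{rel}}$. Indeed, the vanishing statements in Proposition \ref{prop:infinity} and Lemma \ref{lem:manylines} hold for $V$ and for $V_0$, the latter being the case $M=1$. They persist after tensoring with $\Log_\nu$, so they hold for $\HH_{\mathrm{rel}}$. The rest of the proof uses only long exact sequences, transfer, and the vanishing of cohomology in negative degrees.
\end{remark}

\subsection{A sieve}\label{subsec:sieve}

We define a complex $\cG$ on the affine space of monic polynomials $f'=f/f_\Sigma$. For $\HH$, it is the extension by zero of $\cK^\vee$ from the locus where $f'\equiv b\bmod M$ and $f+h_2,\dots,f+h_k$ are squarefree. For $\HH_{\mathrm{rel}}$, take the cone of the dual map from the skyscraper sheaf at $b$ to $\Log_\nu^\vee[2\deg M]$, pull it back, and extend by zero. In this case $\cG$ is an inverse system indexed by $\nu$, and vanishing is to be understood in the sense of pro-objects. In both cases, the $i$th group attached to $\cL$ is Poincar\'e dual to
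\[
H_c^{2(\dim S-\deg M)-i}(S,\cL^\vee\otimes\cG).
\]

\begin{lemma}\label{lem:sieve}
Let $B\leq n/6$. Suppose that for every progression $Y$ of polynomials $f'$ whose modulus is prime to $M$ and has degree at most $3B$, we have
\begin{equation}\label{eq:hyp}
H^i_c(Y,\cG)=0\qquad\text{for }i>2(\dim Y-\deg M)-B.
\end{equation}
Then elementary local systems on strata of size at most $B$ are $B$-acyclic.
\end{lemma}

\begin{proof}
Fixing the $z_a$ and the $g(z_a)$ restricts $f'$ to a progression $Y$ of modulus $\prod_a(t-z_a)^{m_a+1}$. Put $d=\dim Y-\deg M\geq n-B$. Let $\mathcal B(g)$ be the set of roots of $g$ which are multiple or lie in $\Sigma$, and let $Y^\circ\subset Y$ be the locus where $\mathcal B(g)$ is empty. By the Leray spectral sequence with compact supports, it suffices to show that $H^i_c(Y^\circ,\cG)=0$ for $i>2d-B$.

The sets $\mathcal B(g)$ form a finite scheme over $Y$. Let $\mathcal D$ be the direct image of its constant sheaf. The extension by zero of the constant sheaf on $Y^\circ$ is resolved by the Koszul complex
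\[
\Ql\to\mathcal D\to\wedge^2\mathcal D\to\cdots.
\]
Its $s$th term is the direct image with compact supports of the sign local system on the space of pairs consisting of $g$ and an $s$-element subset of $\mathcal B(g)$. On the support of $\cG$, these subsets avoid the roots of $M$.

Consider the subsets with $s_1$ points in $\Sigma$ and $s_2$ points outside it. They vary in dimension $s_2$, and each imposes a congruence of degree $s_1+2s_2\leq n$. If $s\leq B$, then by \eqref{eq:hyp} they contribute only in degrees at most
\[
s+2s_2+2(d-s_1-2s_2)-B=2d-s-B.
\]
If $s>B$ and $s_1+2s_2\leq d$, the trivial bound by dimension gives $2d-s$. If $s_1+2s_2>d$, it gives $s+2s_2\leq3n/2$. All three bounds are at most $2d-B$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:vanishing}}\label{subsec:proof}

We induct on $k$. Reorder so that $\pi_k$ has no invariants, and translate $f$ so that $h_1=0$. Let $B=\lceil\delta n\rceil$, with $\delta$ sufficiently small in terms of the groups and of the constant for $k-1$. Let $M$ be the modulus of $\cP$, and let $\Sigma$ be the set of roots of $Mh_2\cdots h_k$.

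By duality, we must show that the compactly supported cohomology of the dual local system vanishes above degree $2\dim\cP-B$. Stratify $U$ by the factor $f_\Sigma$ of $f$ with roots in $\Sigma$. The pieces with $\deg f_\Sigma\geq2B$ have codimension at least $B$, so they may be ignored. Fiber each remaining piece over the class $b$ of $f/f_\Sigma$ modulo $M$. The fibers are the smooth varieties $S_V$, for $S$ the stratum with no marked points, and $S$ has size at most $3B$. So it suffices to prove that $\pi_1$ is $B$-acyclic on $S$. Note that $\pi_1$ is standard for $H=H_1$.

Suppose $k\geq2$. By induction and duality, \eqref{eq:hyp} holds with $(300|D|)^{|H|}\cdot3B$ in place of $B$, if $\delta$ is small. Now Lemma \ref{lem:sieve} and Proposition \ref{prop:devissage} show that $\pi_1$ is $3B$-acyclic.

Suppose $k=1$. Any progression $Y$ as in Lemma \ref{lem:sieve} is the product of $\kappa[t]/M$ with an affine space. So $H_c^*(Y,\cG)$ vanishes for the relative version of $\cG$, because $\varinjlim H^*(J,\Log_\nu)=\Ql$. By Lemma \ref{lem:sieve} and Remark \ref{rem:relative}, we get $\HH^i_{\mathrm{rel}}(\pi_1)=0$ for $i<3B$. By Corollary \ref{cor:LL}, we also have $H^i(S_{V_0},\pi_1\otimes\Log_\nu)=0$ for $i<3B$. Therefore $H^i(S_V,\pi_1)=0$ for $i<3B-1$. \qed

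\section{Deducing the joint moments}\label{sec:moments}

We first bound Betti numbers, then count points in progressions, and finally treat prime discriminants. In this section, $C$ and all implied constants depend only on $H_1,\dots,H_k$.

\subsection{A bound on Betti numbers}

Let $X_n^H\to\Conf_n$ be the pointed Hurwitz scheme over $\F_q$ of geometrically connected $H\rtimes\Z/2\Z$-covers with inertia of order $2$, with trivial monodromy at infinity if $n$ is even. By class field theory, the fiber over $f\in\Conf_n(\F_q)$ has $|H|\cdot|\Surj(\Cl(\OO_f),H)|$ rational points; see the proof of \cite[Theorem 5.4.1]{LL24}. For $n$ large in terms of $H$, exactly $|H|c_n(H)$ geometric components are defined over $\F_q$, by \cite[Proposition 5.3.3]{LL24}. Let $\pi^H$ be the complement of the geometric invariants in the permutation local system of this cover. Then
\begin{equation}\label{eq:trace}
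|\Surj(\Cl(\OO_f),H)|=c_n(H)+\frac1{|H|}\tr(\Frob_f\mid\pi^H).
\end{equation}
Geometrically, $\pi^H$ is a summand of $W_n^H$ without invariants. Let $\mathcal R$ be the permutation local system of the roots on $\Conf_n$.

\begin{lemma}\label{lem:betti}
Let $U$ be as in Theorem \ref{thm:vanishing}. For each $i$, let $\pi_i$ be either trivial or $\pi^{H_i}$, and let $0\leq e_i\leq n$. Then
\[
\sum_j\dim H^j_c\Big(U,\bigotimes_i(\pi_i\otimes\wedge^{e_i}\mathcal R)(f+h_i)\Big)\leq C^n.
\]
\end{lemma}

\begin{proof}
By \cite[Theorem 12]{Kat}, a subvariety of $\A^N$ defined by $r$ equations of degree at most $d$ has total compactly supported Betti number at most $3(d+3)^{N+r}$. So it suffices to bound our cohomology by that of $n^{O(1)}$ varieties, each defined by $O(n)$ equations of bounded degree in $O(n)$ variables. Divisibility and coprimality of polynomials of degree $O(n)$ can be expressed in this way, by adjoining the coefficients of the quotient or of the unique B\'ezout identity of smallest degree. In particular this applies to $U$.

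Consider the family over $\Conf_n$ of affine lines with the roots of $f$ removed. Its compactly supported direct image is $\mathcal R[-1]\oplus\Ql[-2]$. Indeed, the extension class is the Euler class of the trivial normal bundle of the divisor of roots. Taking symmetric powers, $\wedge^e\mathcal R[-e]$ is a summand of the compactly supported direct image from the family of monic polynomials of degree $e$ prime to $f$. This accounts for the exterior powers.

Let $C_f$ be the affine curve $y^2=f$. Geometrically, $X_n^H$ is a union of components of $|H|$ copies of the cover with fiber $H^1_c(C_f,H)$. By Poincar\'e duality and the Fourier transform, this cover has the same permutation local system as the one with fiber $H^1(C_f,H^\vee)$. Taking fiber products, it remains to describe the cover with fiber $H^1(C_f,\mu_N)$.

Let $\infty_1,\infty_2$ be the points at infinity of $C_f$, which coincide if $n$ is odd. By Kummer theory, each class is represented by a function $\beta$, unique up to a scalar, with
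\[
\operatorname{div}\beta=N(E-e\infty_1)+j(\infty_2-\infty_1).
\]
Here $0\leq j<N$, with $j=0$ if $n$ is odd. The divisor $E$ is effective, its degree $e$ is at most the genus, and it contains neither $\infty_1$ nor a fiber of the map to $\PP^1$. The affine part of $E$ is given by a unique ideal $(a,y-b)$ with $a$ monic, $\deg b<\deg a$ and $a\mid f-b^2$.

The values of $e$, $j$ and $\deg a$ divide the cover into $O(n^2)$ locally closed pieces. On each of them, $E$ and $\beta$ vary algebraically, by cohomology and base change. Write $\beta=u+vy$. The order of its pole at $\infty_1$ and a normalization of the scalar are conditions on the top coefficients of $u$ and $v$. The remaining condition is $(\beta)=(a,y-b)^N$. It says that $u^2-fv^2$ is a nonzero multiple of $a^N$ by a constant, and that $a^i\mid\beta(y+b)^i$ for $i\leq N$. So each piece is, up to universal homeomorphism, a variety of the required kind.
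\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We prove a version for progressions. For $f\in\cF$, put
\[
\Phi(f)=\prod_{i=1}^k|\Surj(\Cl(\OO_{f+h_i}),H_i)|-\prod_{i=1}^kc_n(H_i).
\]

\begin{theorem}\label{thm:progressions}
There are $C$ and $\delta>0$, depending only on the $H_i$, such that the following holds for $q,n,h_i$ as in Theorem \ref{thm:main}. For every progression $\cP$ over $\F_q$ whose modulus has degree at most $\delta n$,
\[
\Big|\sum_{f\in\cF\cap\cP}\Phi(f)\Big|\leq q^{\dim\cP-\delta n}.
\]
\end{theorem}

\begin{proof}
Expand $\Phi$ using \eqref{eq:trace}. We obtain a bounded combination of the trace functions of local systems $\bigotimes_i\pi_i(f+h_i)$, where each $\pi_i$ is trivial or $\pi^{H_i}$, and at least one is $\pi^{H_i}$. These are pure of weight $0$. Let $\delta_0$ be the constant in Theorem \ref{thm:vanishing}. By that theorem and duality, their compactly supported cohomology on $U$ vanishes above degree $2\dim\cP-\delta_0n$. The trace formula, Deligne's bound \cite{Del} and Lemma \ref{lem:betti} show that the sum is $O(C^nq^{\dim\cP-\delta_0n/2})$. This gives the result with $\delta=\delta_0/4$, once $q$ is large.
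\end{proof}

Exactly $q^{n-1}$ monic polynomials of degree $n\geq2$ are not squarefree, so $|\cF|\geq(1-k/q)q^n$. Theorem \ref{thm:main} therefore follows from the case $\cP=\A^n$, after decreasing $\delta$. \qed

\begin{proof}[Proof of Corollary \ref{cor:iizuka}]
By Theorem \ref{thm:main}, the mean of $\prod_i|\Surj(\Cl(\OO_{f+h_i}),H_i)|$ is bounded below by a positive constant. The function $|\Surj(-,H)|^2$ is a sum of functions $|\Surj(-,H')|$ with $H'\subset H\times H$. So the same theorem bounds the mean square from above. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:primes}}

In this subsection $\mu$ denotes the M\"obius function. For squarefree $f$ of degree $n$, we have
\[
\mathbf 1_{f\text{ irreducible}}=-\frac1n\sum_{e=0}^ne\sum_{\substack{u\mid f\\\deg u=e}}\mu(u),\qquad\sum_{\substack{u\mid f\\\deg u=e}}\mu(u)=(-1)^e\tr(\Frob_f\mid\wedge^e\mathcal R).
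\]
Substitute this for each $f+h_i$ which is required to be irreducible. It suffices to save a power of $q^n$ for each of the $n^{O(1)}$ tuples of degrees $(e_i)$. Let $\delta$ be as in Theorem \ref{thm:progressions}, and put $\delta_1=\delta/2k$.

Suppose all $e_i\leq\delta_1n$. There are at most $q^{\delta n/2}$ tuples of divisors $u_i$. For each, the conditions $u_i\mid f+h_i$ are inconsistent or define a progression. By Theorem \ref{thm:progressions}, the total is at most $q^{n-\delta n/2}$.

Otherwise we may assume $e_1>\delta_1n$ and $h_1=0$. After expanding $\Phi$, we have the trace functions of local systems as in Lemma \ref{lem:betti}. As in the proof of Theorem \ref{thm:progressions}, it suffices to show that their cohomology on $U$ vanishes below degree $r=\lceil\delta_2n\rceil$, for a small $\delta_2>0$. As in \S\ref{subsec:proof}, it is enough to prove that $\pi_1\otimes\wedge^{e_1}\mathcal R$ is $r$-acyclic on the stratum with no marked points, for $M=1$ and $\deg f_\Sigma\leq r$. Here the other factors make up $\cK$.

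On this stratum, $\wedge^{e_1}\mathcal R$ is a sum of direct images of the sign local system of $u$, from covers parametrizing divisors $u\mid g$ of degree at least $e_1-r\geq4r$. By transfer, we may pass to the finite \'etale cover on which an unordered set $A_1$ of $4r$ roots of $u$ is marked. We then push forward along the map forgetting the rest of $u$. On the resulting local system, a half twist of two points of $A_1$ acts as $-1$ times an operator of odd order. It therefore has no invariants, and Proposition \ref{prop:infinity}(b) applies. \qed

\end{document}
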